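\documentclass[a4paper]{amsart}
\usepackage[textwidth=15cm,top=3cm,bottom=3cm,hcentering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}^\infty}
\newcommand{\Hom}{\operatorname{Hom}}
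\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\id}{\mathrm{id}}

\title{On the torsion homotopy types of projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every simply-connected space of finite type with the rational homotopy type of $(\CP)^r$, $r\geq 2$, agrees with a smooth complex projective variety in any prescribed range of degrees. So does $K\times\CP\times\CP$, for every connected space $K$ with finite homotopy groups. This extends a theorem of Serre and Atiyah--Hirzebruch from finite groups to Postnikov systems of finite groups. The method is to carry out Quillen's plus construction within projective geometry.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

It is a classical problem to decide which homotopy types are carried by smooth complex projective varieties. Over the rationals there are strong restrictions. The cohomology has a Hodge structure and satisfies the hard Lefschetz theorem, and by Deligne--Griffiths--Morgan--Sullivan \cite{DGMS} it determines the rational homotopy type.

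Much less is known at a prime $\ell$. On the side of restrictions, Cirici and Horel \cite{CH1,CH2} have used weights in \'etale cohomology to obtain torsion versions of formality. They show in \cite{CH2} that, for a simply-connected variety on whose $\ell$-adic cohomology Frobenius has eigenvalues of Tate type, the cohomology ring determines a tame part of the $\ell$-adic homotopy type. They obtain in the same way tame models for its configuration spaces. Examples of Ekedahl \cite{Ek1}, with non-zero Massey products mod $\ell$, show that some hypothesis is needed. This leaves open what the $\ell$-adic homotopy type of a projective variety can be in general. A form of this question for smooth varieties has recently been raised by Hu and Wang \cite[Question 0.1]{HW}.

On the side of constructions, the basic result goes back to Serre. Call a connected space $K$ \emph{projectively approximable} if, for every $n\geq 2$, there is a smooth complex projective variety $X$ of dimension $n$ with an $n$-connected map $X\to K$. Thus $X$ and $K$ have the same Postnikov tower in degrees less than $n$, which is the range of the Lefschetz hyperplane theorem. Serre \cite{Se} and Atiyah--Hirzebruch \cite{AH} proved that $BG\times\CP$ is projectively approximable for every finite group $G$. The idea was later extended to classifying spaces of algebraic groups, see \cite{To2,Ek2}. In Serre's varieties the universal cover is a complete intersection, so the construction gives no freedom in the higher homotopy groups. To our knowledge, it was not known for any $j\geq 2$ whether $K(\ZZ/\ell,j)$ becomes projectively approximable after multiplication by copies of $\CP$.

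\medskip

In this paper we realize all Postnikov systems of finite groups, and also all ways of twisting them over two or more copies of $\CP$. The main result is the following.

\begin{thmintro}[Theorem \ref{thm:main}]\label{thmA}
Let $K$ be a connected space and $r\geq 2$. Assume that there is a map $K\to(\CP)^r$ which is surjective on $\pi_2$ and whose homotopy fiber has finite homotopy groups. Then $K$ is projectively approximable.
\end{thmintro}

\begin{corollary*}[Corollaries \ref{cor:product} and \ref{cor:simply}]
The following spaces are projectively approximable.
\begin{enumerate}
\item $K\times\CP\times\CP$, for any connected space $K$ with finite homotopy groups.
\item Any simply-connected space of finite type which is rationally equivalent to $(\CP)^r$ for some $r\geq 2$.
\end{enumerate}
\end{corollary*}

For instance, any finite abelian groups $A_3,\dots,A_{n-1}$ occur as the homotopy groups $\pi_3,\dots,\pi_{n-1}$ of a simply-connected smooth projective $n$-fold with $\pi_2=\ZZ^2$, and with arbitrary $k$-invariants. Part (2) says that for these rational homotopy types there is no integral or $\ell$-adic obstruction at all to approximation by projective varieties.

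Here is the plan of the proof. We first approximate $K$ \emph{homologically} by the classifying space of a group $H$ which is a central extension of a finite group by a torus. Serre's construction applies to $BH$, but it gives a variety with a large fundamental group and with none of the desired higher torsion homotopy. One has to apply the plus construction to this variety, that is, to attach cells of dimensions two and three, and the difficulty is to do this algebraically. We achieve it by embedding the variety as an exceptional divisor in a larger one. The geometric input is a gluing theorem.

\begin{thmintro}[Theorem \ref{thm:amalgam}]\label{thmB}
Let $H$ be a complex algebraic group whose identity component is a central torus of rank at least two. Let $H_1$ be the kernel of a character of $H$ whose restriction to this torus is non-trivial and not primitive. Let $\Gamma$ be an algebraic group with central identity component which contains $H_1$ with finite index. Then the homotopy pushout of $B\Gamma\leftarrow BH_1\to BH$ is projectively approximable.
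\end{thmintro}

This pushout is the plus construction of $BH$, in a range, when $\Gamma$ has the same homology as $H_1$ and a certain central element of $H_1$ has a large normal closure in $\Gamma$. The algebraic input provides such a group.

\begin{thmintro}[Theorem \ref{thm:embedding}]\label{thmC}
Let $P$ be a perfect normal subgroup of a finite group $C$, and let $N\geq 1$. There is a finite group $G\supset C$ to which the projection $C\to C/P$ extends, such that $C$ and $G$ have the same homology in degrees $\leq N$ with coefficients in any $C/P$-module, and such that each non-trivial element of $P$ normally generates the kernel of $G\to C/P$.
\end{thmintro}

The proof of Theorem \ref{thmC} also rests on weights, this time for the multiplicative group of a finite field, as in the work of Quillen \cite{Qu} and Nesterenko--Suslin \cite{NS}.

Theorem \ref{thmA} also delimits the results of \cite{CH2}. For every prime $\ell$ it gives a simply-connected sixfold, with rational cohomology generated by divisors in degrees $\leq5$, none of whose configuration spaces is modeled over $\FF_\ell$ by the algebra of Kriz and Totaro (Corollary \ref{cor:conf}).

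\subsection*{Perspectives}
Two questions are not settled here. The hyperplane class forces at least one factor $\CP$, and our construction spends a second one on the exceptional divisor. We do not know whether Theorem \ref{thmA} holds for $r=1$. More generally, one may ask whether the projective approximability of a simply-connected space of finite type depends only on its rational homotopy type, possibly after multiplication by copies of $\CP$.

\subsection*{Organization of the paper}
Section \ref{sec:amalgams} contains the algebraic geometry and proves Theorem \ref{thmB}. Section \ref{sec:groups} is about finite groups and ends with Theorem \ref{thmC}. Neither of them uses the other. In Section \ref{sec:main} we put the two together to prove Theorem \ref{thmA}, and we give the applications to homotopy groups and to configuration spaces.

\section{Projective models of amalgams}\label{sec:amalgams}

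Varieties are complex and carry the analytic topology. A map is $n$-connected if its homotopy fibers are $(n-1)$-connected.

\subsection{Rationale}
In Serre's construction, a finite group $G$ acts on a large projective space, freely outside a subset of high codimension, and one cuts the quotient by general hyperplanes. The principle behind it is the following.

\begin{lemma}\label{lem:lefschetz}
Let $\overline M$ be an irreducible projective variety of dimension greater than $n\geq 2$. Let $M\subset \overline M$ be a smooth Zariski open subset whose complement has codimension greater than $n$. Then a general linear section $X$ of $\overline M$ of dimension $n$ is smooth, is contained in $M$, and the inclusion $X\to M$ is $n$-connected.
\end{lemma}

\begin{proof}
The first two claims follow from a dimension count and Bertini's theorem. For the last one, apply repeatedly the quasi-projective Lefschetz theorem \cite[Part II, \S1.2]{GM}: the inclusion of a general hyperplane section in a smooth connected quasi-projective variety of dimension $d$ is $(d-1)$-connected.
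\end{proof}

So we may ignore singularities of high codimension. To kill an element $g$ of the fundamental group $G$, we must add a divisor with meridian $g$. We obtain it by blowing up a subvariety fixed by $g$, with weights chosen so that $g$ becomes a reflection. An important point is that this subvariety need not be a whole component of the fixed locus. Its stabilizer can then be any subgroup of $G$ which contains $g$ in its center.

\subsection{Toral groups}

\begin{definition}
A \emph{toral group of rank $r$} is a complex algebraic group whose identity component is central and is identified with $(\CC^\times)^r$.
\end{definition}

\begin{lemma}\label{lem:free}
Let $R$ be a faithful representation of a toral group and let $a\geq 1$. The points of $R^{\oplus a}$ with non-trivial stabilizer form a finite union of linear subspaces of codimension at least $a$.
\end{lemma}

\begin{proof}
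The fixed subspace of an element $h\neq 1$ is $(R^h)^{\oplus a}$, which has codimension at least $a$. Fix a representative $h_0$ of the component of $h$. Then $R^h$ is a sum of simultaneous eigenspaces of $h_0$ and of the central torus. Hence only finitely many subspaces $R^h$ occur.
\end{proof}

By general position, the complement of a finite union of subspaces of codimension at least $a$ in a complex vector space is $(2a-2)$-connected.

\begin{definition}\label{def:datum}
A \emph{gluing datum} consists of:
\begin{enumerate}
\item a toral group $H$ of rank $r\geq 2$;
\item a character $u\colon H\to\CC^\times$ given on the identity component by $(t_1,\dots,t_r)\mapsto t_r^e$, with $e\geq 2$;
\item a toral group $\Gamma$ of rank $r-1$ containing $H_1:=\ker u$ with finite index.
\end{enumerate}
Its \emph{amalgam} $\Pi$ is the homotopy pushout of $B\Gamma\leftarrow BH_1\to BH$.
\end{definition}

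The groups of Theorem \ref{thmB} take this form after a change of coordinates on the torus. We attach some notation to a gluing datum. Let $T=(\CC^\times)^{r-1}$ be the common identity component of $H_1$ and $\Gamma$, and put
\[G=\Gamma/T,\qquad C=H_1/T,\qquad \lambda(s)=(1,\dots,1,s)\in H,\qquad g=\lambda(\zeta),\]
where $\zeta=\exp(2\pi i/e)$. The element $g$ is central in $H_1$, and its image in $C$ has order $e$. The map $(h,s)\mapsto h\lambda(s)$ induces an isomorphism
\begin{equation}\label{eq:H}
(H_1\times\CC^\times)/\langle(g^{-1},\zeta)\rangle\cong H.
\end{equation}
In particular $\pi_0H=C/\langle g\rangle$. By van Kampen's theorem,
\begin{equation}\label{eq:pi1}
\pi_1\Pi=G/\langle\!\langle g\rangle\!\rangle,
\end{equation}
where $\langle\!\langle g\rangle\!\rangle$ is the normal closure of $g$ in $G$.

\subsection{Approximation of amalgams}

\begin{theorem}\label{thm:amalgam}
The amalgam of a gluing datum is projectively approximable.
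\end{theorem}

\begin{proof}
Fix $n\geq 2$ and put $a=n+1$.

\smallskip\noindent\emph{Step 1: representations.}
For $1\leq i<r$, let $\chi_i$ be the $i$-th coordinate of $T$. Put
\[A_i=\Ind_T^{H_1/\langle g\rangle}\chi_i,\qquad
V_i=\big(\Ind_{H_1}^\Gamma A_i\oplus\Ind_T^\Gamma\chi_i\big)^{\oplus a},\qquad V=\bigoplus_iV_i.\]
The torus $T$ acts on $V_i$ through $\chi_i$. As a representation of $H_1$ we have $V_i=V_i'\oplus V_i''$, where $V_i'=A_i^{\oplus a}$ is the summand belonging to the trivial coset of $H_1$ and $V''_i$ is the sum of all the other summands. Note that
\begin{equation}\label{eq:translate}
\gamma V_i'\subset V_i''\quad\text{for }\gamma\in\Gamma\setminus H_1.
\end{equation}
Write $V'=\bigoplus_i V_i'$ and $W=\bigoplus_i V_i''$. The element $g$ acts trivially on $V'$. Decompose $W=W_1\oplus\dots\oplus W_e$, where $g$ acts on $W_j$ by $\zeta^j$. By \eqref{eq:H}, the action of $H_1$ on $V=V'\oplus W$ extends to $H$, if we let $\lambda(s)$ act trivially on $V'$ and by $s^j$ on $W_j$.

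Both for $\Gamma$ and for $H$, the space $V$ is a sum of $a$ copies of a faithful representation. For $\Gamma$ this is because $\bigoplus_i\Ind_T^\Gamma\chi_i$ is faithful. For $H$, the sum $\bigoplus_i A_i$ is faithful for $H_1/\langle g\rangle=H/\lambda(\CC^\times)$. Moreover $\lambda(\CC^\times)$ acts faithfully, because $\Ind_T^\Gamma\chi_1$ is a multiple of the regular representation of $\langle g\rangle$ and so $W_1\neq0$.

Let $\Omega_\Gamma\subset V$ be the set of points with trivial stabilizer in $\Gamma$. Let $\Omega_H\subset V$ be the set of points $(v',w)$ with trivial stabilizer in $H$ and with all the components $v'_i\in V_i'$ non-zero. By Lemma \ref{lem:free}, the complements of both sets have codimension at least $a$, and both sets are $(2a-2)$-connected. Points of $\Omega_\Gamma$ have a non-zero component in each $V_i$, and points of $\Omega_H$ have $w\neq0$. Hence the actions of $\Gamma$ on $\Omega_\Gamma$ and of $H$ on $\Omega_H$ are free and proper, and we get smooth varieties
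\[U=\Omega_\Gamma/\Gamma,\qquad E=\Omega_H/H.\]

\smallskip\noindent\emph{Step 2: a projective variety.}
The finite group $G$ acts on $Q=\prod_i\PP(V_i)$, and $U$ is the quotient of the free locus. The subvariety $F=\prod_i\PP(V_i')$ is stable under $C$ and is fixed pointwise by $g$, so it misses the free locus. Let $Q'\subset Q$ be the open set where all the $v_i'$ are non-zero. It is a vector bundle over $F$ with fiber $W$. By \eqref{eq:translate}, the translates $\gamma F$ with $\gamma\in G\setminus C$ lie outside $Q'$. In particular the translates of $F$, indexed by $G/C$, are pairwise disjoint.

Give weight $j$ to the linear coordinates on $W_j$. For $k\geq0$, let $\mathcal J_k\subset\mathcal O_Q$ be the ideal which is trivial outside $F$ and is generated on $Q'$ by the monomials of weight at least $k$. It is $C$-invariant. The weighted blow-up of all the translates of $F$,
\[\widetilde Q=\operatorname{Proj}_Q\bigoplus_{k\geq 0}\ \bigcap_{\gamma\in G/C}\gamma\mathcal J_k,\]
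is an irreducible projective $G$-variety. Let $\overline M=\widetilde Q/G$, which is again projective. Let $\widetilde Q'$ and $\widetilde E$ be the preimages of $Q'$ and $F$ in $\widetilde Q$. The usual description of a weighted blow-up reads
\[\widetilde Q'=\{(v',w,t)\in V'\times W\times\CC\;;\;\text{all }v_i'\neq0,\ w\neq 0\}/(T\times\CC^\times).\]
Here $s\in\CC^\times$ multiplies $w_j$ by $s^j$ and $t$ by $s^{-1}$, the map to $Q'$ sends $(v',w,t)$ to $(v',\sum_j t^jw_j)$, and $\widetilde E$ is given by $t=0$.

To form $\widetilde Q'/C$ we divide by $H_1\times\CC^\times$. The element $(g^{-1},\zeta)$ fixes $v'$ and $w$ and multiplies $t$ by $\zeta^{-1}$. Setting $y=t^e$ and using \eqref{eq:H}, we find
\begin{equation}\label{eq:chart}
\widetilde Q'/C=\{(v',w,y)\;;\;\text{all }v_i'\neq0,\ w\neq 0\}/H,
\end{equation}
where $H$ acts on $(v',w)$ as in Step 1 and on $y$ by $u^{-1}$. So $E$ is an open subset of $\widetilde E/C$, with complement of codimension at least $a$.

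\smallskip\noindent\emph{Step 3: a smooth open subset.}
The variety $\overline M$ is the disjoint union of $(Q\setminus GF)/G$ and $\widetilde E/C$. Let $M=U\cup E\subset\overline M$. Its complement is constructible of codimension at least $a$. We claim that $M$ is open and smooth.

The translates of $\widetilde E$ are compact and pairwise disjoint. So $\widetilde E$ has a $C$-invariant open neighborhood $\mathcal N\subset\widetilde Q'$ which is disjoint from $\gamma\mathcal N$ for all $\gamma\in G\setminus C$. Then $\mathcal N/C$ is an open subset both of $\widetilde Q'/C$ and of $\overline M$. By \eqref{eq:chart}, the open subset $\mathcal L=(\Omega_H\times\CC)/H$ of $\widetilde Q'/C$ is the total space of a line bundle over $E$. Choose an open disc bundle $\nu\subset\mathcal L$, of variable radius, which is contained in $\mathcal N/C$.

Normalizing $y=1$ identifies $\mathcal L\setminus E$ with $\Omega_H/H_1$. Under this identification, the map to $Q/C$ is induced by the inclusion $\Omega_H\subset V$. Write $\nu\setminus E=\Omega'/H_1$, with $\Omega'\subset\Omega_H$ open. A point of $\Omega'$ has trivial stabilizer in $H_1$, and therefore also in $\Gamma$, by the choice of $\mathcal N$. Thus $\Omega'\subset\Omega_\Gamma$, and
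\[M=U\cup\nu,\qquad U\cap\nu=\nu\setminus E=\Omega'/H_1.\]
This shows that $M$ is smooth and open in the analytic topology. Being constructible, it is Zariski open.

\smallskip\noindent\emph{Step 4: the homotopy type.}
Since $\nu$ retracts onto $E$, the space $M$ is the homotopy pushout of
\[\Omega_\Gamma/\Gamma\longleftarrow\Omega'/H_1\longrightarrow\Omega_H/H,\]
where both maps are induced by inclusions of subsets of $V$. The inclusion $\nu\setminus E\subset\mathcal L\setminus E$ is a homotopy equivalence, hence so is the inclusion $\Omega'\subset\Omega_H$ of the principal $H_1$-bundles over these spaces. Thus $\Omega_\Gamma$, $\Omega'$ and $\Omega_H$ are all $(2a-2)$-connected. The three actions are free and proper, so we may replace the quotients by Borel constructions. We get a commutative diagram
\[\xymatrix{
(\Omega_\Gamma)_{h\Gamma}\ar[d]&(\Omega')_{hH_1}\ar[l]\ar[r]\ar[d]&(\Omega_H)_{hH}\ar[d]\\
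B\Gamma&BH_1\ar[l]\ar[r]&BH
}\]
whose vertical maps are $(2a-1)$-connected. It induces a $(2a-1)$-connected map $M\to\Pi$ on homotopy pushouts. As $a>n$ and $\dim Q>n$, Lemma \ref{lem:lefschetz} provides a smooth projective $n$-fold $X$ with an $n$-connected map $X\to M$. The composite $X\to\Pi$ is $n$-connected.
\end{proof}

\section{Finite groups and the plus construction}\label{sec:groups}

By the theorem of Kan and Thurston \cite{KT}, see also \cite{BDH}, every connected space is the target of an acyclic map from the classifying space of a discrete group. We need a version, in a range of degrees, in which the group is finite and in which we control both its composition factors and some of its subgroups. We know of no published statement of this kind, so we give a full proof.

Throughout this section, $N\geq1$ is a fixed integer and $t_{\leq n}$ denotes Postnikov truncation. Fiber products of spaces are homotopy fiber products, and lifts are lifts up to homotopy.

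\subsection{Acyclic maps}

\begin{definition}
A map of connected spaces is \emph{$N$-acyclic} if the reduced integral homology of its homotopy fiber vanishes in degrees $\leq N$. It is \emph{$N$-acyclic mod $p$} if the same holds with coefficients in $\FF_p$.
\end{definition}

\begin{lemma}\label{lem:acyclic}
Let $f\colon A\to B$ be a map of connected spaces.
\begin{enumerate}
\item Maps which are $N$-acyclic (mod $p$) are stable under composition and pullback.
\item If $f$ is $N$-acyclic (mod $p$), then $H_i(B,A;M)=0$ for $i\leq N+1$ and every local system $M$ (of $\FF_p$-vector spaces) on $B$. Conversely, if $\pi_1(f)$ is onto and $H_i(B,A;\ZZ[\pi_1B])=0$ for $i\leq N+1$, then $f$ is $N$-acyclic.
\item If $f$ is $N$-acyclic, then the kernel of $\pi_1(f)$ is perfect. If $A^+$ is the plus construction with respect to this kernel, then $f$ factors through an $(N+1)$-connected map $A^+\to B$.
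\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from the Serre spectral sequence. For the converse in (2), pull back to the universal cover of $B$. The spectral sequence then identifies the first non-zero reduced homology group of the fiber, say in degree $j$, with $H_{j+1}(B,A;\ZZ[\pi_1B])$. In (3), the kernel is a quotient of the fundamental group of the fiber, which is perfect. The induced map $A^+\to B$ is an isomorphism on $\pi_1$, so we conclude by (2) and the relative Hurewicz theorem on universal covers.
\end{proof}

Recall that the homotopy fiber of $A\to A^+$ is acyclic \cite{HH}. If $P$ is a perfect normal subgroup of a finite group $C$, the universal cover of the corresponding space $BC^+$ has the homology of $BP$. Therefore the homotopy groups of $BC^+$ are finite, and only primes dividing $|C|$ divide their orders.

\subsection{Weights on polynomial functors}
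For a prime $p$, put
\[q_p=\begin{cases}p&\text{if }p>N+1,\\ p^{N+1}&\text{if }p\leq N+1,\end{cases}\qquad\qquad\Theta_p=\FF_{q_p}^\times.\]
In this subsection and the next one, we fix $p$ and write $q=q_p$ and $\Theta=\Theta_p$.

A sum of $j$ powers of $p$, with $1\leq j\leq N$, is never divisible by $q-1$. This is clear if $q=p$. Otherwise, reduce the exponents modulo $N+1$, and whenever $p$ terms are equal replace them by a single one. This does not change the sum modulo $q-1$. In the end each of $1,p,\dots,p^N$ occurs at most $p-1$ times and one of them does not occur, so the sum lies strictly between $0$ and $q-1$.

Fix $k\geq1$. Let $R=\ZZ/p^k$ and $O=W(\FF_q)/p^k$, where $W$ denotes Witt vectors. The ring $O$ is free over $R$, and $\Theta$ embeds in $O^\times$ by Teichm\"uller representatives.

\begin{definition}
A functor $\Phi$ from finite $R$-modules to $\FF_p$-vector spaces is \emph{admissible} if $\Phi(0)=0$ and if, for all $M$ and $M'$, the linear map
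\[\FF_p[\Hom(M,M')]\longrightarrow\Hom(\Phi(M),\Phi(M'))\]
kills the $(N+1)$-st power of the augmentation ideal of the group algebra on the left.
\end{definition}

These are the reduced functors of degree $\leq N$ of Eilenberg and Mac Lane \cite{EM}. If $\Phi$ is admissible, $M_0$ is a finite $R$-module, and $D$ is a group acting on $M_0$, then the functors
\[M\mapsto\Phi(M_0\otimes M),\qquad M\mapsto\ker\big(\Phi(M_0\oplus M)\to\Phi(M_0)\big),\qquad M\mapsto H_b(D;\Phi(M_0\otimes M))\]
are admissible. For the second one we use that a power of the augmentation ideal is an ideal, and for the third one that group homology is additive.

\begin{example}\label{ex:EM}
For $j\geq1$ and $1\leq b\leq N$, the functor $\Phi(M)=H_b(K(M,j);\FF_p)$ is admissible. Indeed, given maps $f_0,\dots,f_N\colon M\to M'$, the sum $\sum_{I}(-1)^{|I|}\Phi(\sum_{i\in I}f_i)$ over the subsets $I$ of $\{0,\dots,N\}$ factors through the degree $b$ part of the K\"unneth summand $\widetilde H_*(K(M,j);\FF_p)^{\otimes(N+1)}$ of $H_*(K(M^{N+1},j);\FF_p)$. This part is zero.
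\end{example}

The next lemma is a form of the weight argument of \cite{Qu,NS}.

\begin{lemma}\label{lem:weights}
If $\Phi$ is admissible and $\Lambda$ is a finite $O$-module, then the coinvariants $\Phi(\Lambda)_\Theta$ vanish.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the augmentation ideal of the group algebra $\FF_p[O]$ of the additive group of $O$. The linear map $\FF_p[O]\to\operatorname{End}(\Phi(\Lambda))$ sending $[x]$ to $\Phi(x\cdot\id)$ kills $\mathfrak a^{N+1}$ and $[0]$. It is $\Theta$-equivariant, where $\Theta$ acts on $O$ by multiplication and on the target by composition. The representation $\mathfrak a^j/\mathfrak a^{j+1}$ is a quotient of the $j$-th tensor power over $\FF_p$ of $\mathfrak a/\mathfrak a^2=\FF_q$. Its characters are therefore of the form $\theta\mapsto\theta^{p^{i_1}+\dots+p^{i_j}}$, and they are non-trivial for $1\leq j\leq N$. So the averaging idempotent of $\Theta$ sends $\mathfrak a$ into $\mathfrak a^{N+1}$. Applying it to $[1]-[0]$, we see that it acts as zero on $\Phi(\Lambda)$.
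\end{proof}

For a non-zero finite free $O$-module $\Lambda$, put
\[U(\Lambda)=\Hom_R(\Lambda,R),\qquad D(\Lambda)=U(\Lambda)\rtimes\Theta,\qquad F(\Lambda)=R\oplus\Lambda.\]
The group $D(\Lambda)$ acts on $F(\Lambda)$ by $\xi\cdot(x,l)=(x+\xi(l),l)$ for $\xi\in U(\Lambda)$ and by $\theta\cdot(x,l)=(x,\theta l)$ for $\theta\in\Theta$. The vector $(1,0)$ is invariant. In spite of this, we have the following vanishing.

\begin{lemma}\label{lem:vanishing}
Let $\Lambda_0,\dots,\Lambda_N$ be non-zero finite free $O$-modules. Put $D=\prod_jD(\Lambda_j)$ and $F=\bigotimes_jF(\Lambda_j)$, with tensor products over $R$. Then $H_i(D;\FF_p)=0$ for $1\leq i\leq N$, and $H_i(D;\Phi(F))=0$ for $0\leq i\leq N$ and every admissible $\Phi$.
\end{lemma}

\begin{proof}
Write $D_j=D(\Lambda_j)$ and $F_j=F(\Lambda_j)$. We have $H_i(D_j;\FF_p)=H_i(U(\Lambda_j);\FF_p)_\Theta$, and $\Theta$ acts on the $O$-module $U(\Lambda_j)$ by inverse scalars. The first claim follows from Example \ref{ex:EM}, Lemma \ref{lem:weights} and the K\"unneth formula.

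For the second claim, we show by induction on $s\leq N$ that
\[H_i(D_0\times\dots\times D_s;\Phi(F_0\otimes\dots\otimes F_s))=0\quad\text{for }i\leq s\]
and for all admissible $\Phi$. Let $s=0$, and let $\mathrm{pr}\colon F_0\to R$ be the projection. By Lemma \ref{lem:weights}, applied to the kernel of $\Phi(\mathrm{pr})$, the map $\Phi(\mathrm{pr})$ induces an isomorphism $\Phi(F_0)_\Theta\cong\Phi(R)$. Choose $R$-linear maps $\iota\colon R\to\Lambda_0$ and $\xi\colon\Lambda_0\to R$ with $\xi\iota=\id$. Given $x\in\Phi(R)$, let $z=\Phi(\iota)x\in\Phi(F_0)$. Then $\Phi(\mathrm{pr})z=0$ and $\Phi(\mathrm{pr})(\xi\cdot z)=x$. So every element of $\Phi(F_0)_\Theta$ is represented by a difference $\xi\cdot z-z$, and $H_0(D_0;\Phi(F_0))=0$.

For $s>0$, consider the admissible functors $\Phi_b(M)=H_b(D_0;\Phi(F_0\otimes M))$. The case $s=0$, applied to $\Phi(-\otimes M)$, shows that $\Phi_0=0$. In the Hochschild--Serre spectral sequence
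\[H_i(D_1\times\dots\times D_s;\Phi_b(F_1\otimes\dots\otimes F_s))\Longrightarrow H_{i+b}(D_0\times\dots\times D_s;\Phi(F_0\otimes\dots\otimes F_s)),\]
a non-zero term has $b\geq 1$, and it has $i\geq s$ by induction.
\end{proof}

\subsection{Lowering a Postnikov stage}
We use these modules to move a homotopy group one degree down without changing the homology.

\begin{lemma}\label{lem:move}
Let $\Gamma$ be a finite group and $\widetilde\Gamma\to\Gamma$ a central extension with kernel $\Theta^{N+1}$. Let $Z\to B\Gamma$ be a map with homotopy fiber $K(A,n)$, where $n\geq2$ and $A$ is a finite abelian $p$-group. Put $\widetilde Z=Z\times_{B\Gamma}B\widetilde\Gamma$. There is a connected space $Z'$ with a map $Z'\to\widetilde Z$ such that:
\begin{enumerate}
\item The map $\pi_1Z'\to\widetilde\Gamma$ is onto and its kernel is a finite $p$-group. If $n\geq 3$, then $\pi_{n-1}Z'$ is a finite $p$-group. All the other homotopy groups of $Z'$ vanish.
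\item The composite $Z'\to Z$ is $N$-acyclic mod $p$.
\item If $C$ is a finite group, any map $BC\to\widetilde Z$ for which $C\to\Gamma$ is injective lifts to $Z'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $k$ with $p^kA=0$. The map $Z\to B\Gamma$ is classified by a $\Gamma$-module structure on $A$ and a class $c\in H^{n+1}(\Gamma;A)$. For $0\leq j\leq N$, let $\Theta^{N+1}$ act on $O$ through its $j$-th coordinate, and let $\Lambda_j$ be the induced $\widetilde\Gamma$-module. It is a finite free $O$-module. Since $\Theta^{N+1}$ is central, it acts on all of $\Lambda_j$ by scalars, through the $j$-th coordinate. Put
\[\Gamma'=\Big(\prod_jU(\Lambda_j)\Big)\rtimes\widetilde\Gamma.\]
The kernel of $\Gamma'\to\Gamma$ is the group $D$ of Lemma \ref{lem:vanishing}, and the $D$-module $F$ of that lemma is naturally a $\Gamma'$-module. The tensor product of the vectors $(1,0)$ is $\Gamma'$-invariant and spans a direct summand of the $R$-module $F$.

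Let $I=\Map(\Gamma,A)$ be the coinduced module and $J=I\otimes_RF$. We have inclusions of $\Gamma'$-modules $A\subset I\subset J$. Put $A'=J/A$. Since $H^{n+1}(\Gamma;I)=0$, the inflation of $c$ to $\Gamma'$ is the coboundary of a class $c'\in H^n(\Gamma';A')$. Let $Z'\to B\Gamma'$ be the fibration with fiber $K(A',n-1)$ classified by $c'$. Then (1) holds. Put $Z''=Z\times_{B\Gamma}B\Gamma'$. The $\Gamma'$-equivariant fiber sequence
\[K(J,n)\longrightarrow K(A',n)\longrightarrow K(A,n+1)\]
gives a map $Z'\to Z''$ over $B\Gamma'$, which is a twisted principal fibration with fiber $K(J,n-1)$, classified by an element of $H^n(Z'';J)$. We compose it with the projection $Z''\to\widetilde Z$.

The homotopy fiber of $Z'\to Z$ fibers over $BD$, with fiber $K(J,n-1)$ and with monodromy given by the module structure of $J$. Its Serre spectral sequence has
\[E^2_{i,b}=H_i\big(D;H_b(K(I\otimes F,n-1);\FF_p)\big).\]
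The group $D$ acts trivially on $I$. By Example \ref{ex:EM} and Lemma \ref{lem:vanishing}, these terms vanish for $0<i+b\leq N$. This proves (2).

A map $BC\to\widetilde Z$ lifts to $Z''$, because $\Gamma'\to\widetilde\Gamma$ has a section. The obstruction to lifting it further to $Z'$ lies in $H^n(C;J)$. If $C\to\Gamma$ is injective, then $I$ is a coinduced $C$-module, hence so is $J=I\otimes F$, and $H^n(C;J)=0$. This proves (3).
\end{proof}

\subsection{Resolutions by finite groups}
Each use of Lemma \ref{lem:move} consumes a central subgroup $\Theta_p^{N+1}$. We first assume that the fundamental group contains enough of them. Put
\[s=N(N+1)/2,\qquad m=s(N+1).\]

\begin{proposition}\label{prop:resolution}
Let $Y$ be a connected space with finite homotopy groups which vanish above degree $N+1$, and let $\pi=\pi_1Y$. Let $T\subset\pi$ be a central subgroup which acts trivially on all the groups $\pi_iY$. Assume that $T$ contains a copy of $\Theta_p^m$ for each prime $p$ dividing the order of some $\pi_iY$ with $i\geq2$. Then there are a finite group $G$ and a map $BG\to Y$ such that:
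\begin{enumerate}
\item The map $G\to\pi$ is onto and has nilpotent kernel.
\item For every prime $p$ and every $\FF_p[\pi/T]$-module $M$, we have $H_i(Y,BG;M)=0$ for $i\leq N+1$.
\item If $C$ is a finite group, any map $BC\to Y$ for which $C\to\pi/T$ is injective lifts to $BG$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the finite set of primes in the statement. For $p\in\mathcal P$, choose $T_p\subset T$ isomorphic to $\Theta_p^m$. The homotopy fiber of $Y\to B(\pi/T_p)$ is a simple space whose fundamental group has order prime to $p$. Fiberwise localization at $p$ \cite{BK} gives a factorization
\[Y\longrightarrow Y_p\longrightarrow B(\pi/T_p),\]
where $\pi_1Y_p=\pi/T_p$ and $\pi_iY_p$ is the $p$-primary part of $\pi_iY$ for $i\geq2$. The homotopy fiber of $Y\to Y_p$ is connected with finite homotopy groups of order prime to $p$, so it is $\FF_p$-acyclic. Put $Y_p^\sharp=Y_p\times_{B(\pi/T_p)}B\pi$. A comparison of homotopy groups shows that $Y$ is the fiber product over $B\pi$ of the spaces $Y_p^\sharp$, $p\in\mathcal P$.

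Fix $p\in\mathcal P$. Filter $T_p$ by $s$ direct factors $\Theta_p^{N+1}$ to get a tower of central extensions
\[\pi=\pi^{(s)}\to\pi^{(s-1)}\to\dots\to\pi^{(0)}=\pi/T_p,\]
each with kernel $\Theta_p^{N+1}$. We build a tower of spaces $Z_s\to\dots\to Z_0=Y_p$, with compatible surjections $\pi_1Z_j\to\pi^{(j)}$ whose kernels are finite $p$-groups. Suppose that $Z_j$ is given, that its higher homotopy groups are finite $p$-groups, and that $\pi_iZ_j=0$ for $1<i<n$. Apply Lemma \ref{lem:move} to
\[\Gamma=\pi_1Z_j,\qquad\widetilde\Gamma=\Gamma\times_{\pi^{(j)}}\pi^{(j+1)},\qquad Z=t_{\leq n}Z_j,\]
and put $Z_{j+1}=Z_j\times_ZZ'$. This space has the homotopy groups of $Z_j$ above degree $n$, and those of $Z'$ in degrees $\leq n$. We perform this step for the successive values
\[n=2;\quad 3,2;\quad 4,3,2;\quad\dots;\quad N+1,N,\dots,2.\]
There are $s$ steps, and after them no higher homotopy group is left. So $Z_s=BG_p$, where $G_p$ is an extension of $\pi$ by a finite $p$-group. By Lemma \ref{lem:move}(2), the map $BG_p\to Y_p$ is $N$-acyclic mod $p$.

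Put $Z_j^\sharp=Z_j\times_{B\pi^{(j)}}B\pi$, so that $Z_0^\sharp=Y_p^\sharp$ and $Z_s^\sharp=BG_p$. The map $Z_{j+1}^\sharp\to Z_j^\sharp$ is a pullback of $Z'\to\widetilde Z$. By Lemma \ref{lem:move}(3), any map $BC\to Y_p^\sharp$ for which $C\to\pi/T_p$ is injective lifts to $BG_p$.

Let $G$ be the fiber product over $\pi$ of the groups $G_p$. Then $BG$ is the fiber product over $B\pi$ of the spaces $BG_p$. We get a map $BG\to Y$ which satisfies (1) and (3). For $p\notin\mathcal P$, put $Y_p=B\pi$ and $G_p=\pi$. For any prime $p$, the kernel of $G\to G_p$ has order prime to $p$, so $BG\to Y_p$ is $N$-acyclic mod $p$. As $Y\to Y_p$ has $\FF_p$-acyclic fiber and $M$ is a local system on $Y_p$, we obtain $H_i(Y,BG;M)\cong H_i(Y_p,BG;M)=0$ for $i\leq N+1$.
\end{proof}

We now create the central subgroup, by passing to a fibration whose fiber is one of Dror's acyclic spaces \cite{Dr}.

\begin{theorem}\label{thm:resolution}
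Let $L$ be a connected space with finite homotopy groups, $S$ a non-abelian finite simple group, and $\gamma\colon L\to BS^+$ a map. There are a finite group $G$, a homomorphism $\rho\colon G\to S$ and a map $\phi\colon BG\to t_{\leq N+1}L$ such that:
\begin{enumerate}
\item The map $\phi$ is $N$-acyclic.
\item The map $(\rho,\phi_*)\colon G\to S\times\pi_1L$ is onto and has solvable kernel.
\item Let $C\subset S$ be a subgroup and $\psi\colon BC\to L$ a map such that $\gamma\psi$ is homotopic to the canonical map $BC\to BS^+$. Then there is a homomorphism $\iota\colon C\to G$ such that $\rho\iota$ is injective and $\phi\circ B\iota$ is homotopic to the composite of $\psi$ with $L\to t_{\leq N+1}L$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose an integer $b\geq(N+1)^{N+1}$ which is at least $|S|$ and at least the order of each $\pi_iL$ with $i\leq N+1$. Put $d=b!$. For every prime $p\leq b$ we have $q_p-1\leq b$, so $\Theta_p$ embeds in $\ZZ/d$. Every prime dividing $d$ is at most $b$.

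Let $\mathfrak b$ be the augmentation ideal of $(\ZZ/d)[S]$. Its coinvariants $\mathfrak b_S=H_1(S;\ZZ/d)$ vanish. The $S$-invariant bilinear form for which the elements of $S$ are orthonormal takes the value $\langle\sigma-1,\sigma'-1\rangle=1$ on $\mathfrak b$, for distinct $\sigma,\sigma'\neq1$. Let $\mathcal H=\mathfrak b\times\mathfrak b\times\ZZ/d$ be the Heisenberg group with product
\[(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+\langle x,y'\rangle).\]
The group $\mathcal H^m\rtimes S$ is perfect: commutators with $S$ generate all the copies of $\mathfrak b$, and commutators of these generate all the copies of $\ZZ/d$. It is a central extension, with kernel $(\ZZ/d)^m$, of the perfect group
\[\widehat S=(\mathfrak b\times\mathfrak b)^m\rtimes S,\]
and this extension splits over $S$. The five-term exact sequence gives a surjection
\begin{equation}\label{eq:schur}
\pi_2(B\widehat S^+)=H_2(\widehat S;\ZZ)\longrightarrow(\ZZ/d)^m
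\end{equation}
which vanishes on the image of $\pi_2(BS^+)$.

Map $L$ to $B\widehat S^+$ through $\gamma$ and the inclusion $S\subset\widehat S$, and put
\[Y_\infty=L\times_{B\widehat S^+}B\widehat S,\qquad Y=t_{\leq N+1}Y_\infty.\]
The homotopy groups of $Y$ are finite, and their orders involve only primes $\leq b$. The map $\pi_1Y\to\widehat S\times\pi_1L$ is onto. Its kernel $T$ is the cokernel of $\pi_2L\to\pi_2(B\widehat S^+)$. By \eqref{eq:schur}, the finite abelian group $T$ surjects onto $(\ZZ/d)^m$, and so it contains a copy of this group.

We check that $T$ is central and acts trivially on the homotopy groups. Let $Y'$ and $Y''$ be the homotopy fibers of $L\to B\widehat S^+$ and of $B\widehat S\to B\widehat S^+$. They are the fibers of the two projections of $Y_\infty$. The loop space of $B\widehat S^+$ acts on each of them. Hence the image of $\pi_2(B\widehat S^+)$ in $\pi_1Y'$ acts trivially on $\pi_iY'$ for all $i\geq1$, and similarly for $Y''$. Both images map onto $T$. The images of $\pi_1Y'$ and $\pi_1Y''$ are the kernels of the maps from $\pi_1Y$ to $\widehat S$ and to $\pi_1L$, so they generate $\pi_1Y$. Thus $T$ is central. Since $\pi_iY'=\pi_iY_\infty$ for $i\geq2$, it acts trivially on these groups.

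Proposition \ref{prop:resolution} now gives a map $BG\to Y$. Let $\phi$ be its composite with $Y\to t_{\leq N+1}L$, and let $\rho$ be the composite $G\to\widehat S\to S$. Part (2) is clear.

The fiber $Y''$ of $Y_\infty\to L$ is acyclic and the truncation maps are $(N+2)$-connected. So $H_i(t_{\leq N+1}L,Y;M)=0$ for $i\leq N+1$ and every $\pi_1L$-module $M$. Together with Proposition \ref{prop:resolution}(2), this gives
\[H_i(t_{\leq N+1}L,BG;\FF_p[\pi_1L])=0\quad\text{for }i\leq N+1\]
and all primes $p$. The corresponding groups with coefficients in $\ZZ[\pi_1L]$ are finitely generated, so they vanish too. Part (1) follows from Lemma \ref{lem:acyclic}(2).

In (3), the map $\psi$, the inclusion $C\subset\widehat S$ and the given homotopy define a map $BC\to Y$, for which $C\to\pi_1Y/T=\widehat S\times\pi_1L$ is injective. By Proposition \ref{prop:resolution}(3) it lifts to a map $BC\to BG$. This lift is induced by a homomorphism $\iota$, and $\rho\iota$ is conjugate to the inclusion of $C$ in $S$.
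\end{proof}

\subsection{An embedding theorem}

\begin{theorem}\label{thm:embedding}
Let $P$ be a perfect normal subgroup of a finite group $C$. There are a finite group $G\supset C$ and a homomorphism $G\to C/P$ extending the projection, such that:
\begin{enumerate}
\item For every $C/P$-module $M$, the map $H_i(C;M)\to H_i(G;M)$ is an isomorphism for $i\leq N$.
\item The kernel of $G\to C/P$ is the normal closure in $G$ of any non-trivial element of $P$.
\end{enumerate}
\end{theorem}

\begin{proof}
Embed $C$ in a non-abelian simple alternating group $S$. Let $\psi\colon BC\to L=BC^+$ be the plus construction with respect to $P$. Since $BS^+$ is simply-connected, the map $BC\to BS^+$ factors through a map $\gamma\colon L\to BS^+$. Theorem \ref{thm:resolution} gives $G$, $\rho$, $\phi$ and an injection $\iota\colon C\to G$. After conjugating $\iota$, we may assume that $\phi_*\iota$ is the projection to $\pi_1L=C/P$. Both $BC$ and $BG$ map to $t_{\leq N+1}L$ by $N$-acyclic maps, compatibly with $B\iota$. This proves (1).

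Let $P_G$ be the kernel of $\phi_*$. It is perfect by Lemma \ref{lem:acyclic}(3). Let $P'\subset P_G$ be the normal closure of a non-trivial element of $\iota(P)$. Then $\rho(P')$ is a non-trivial normal subgroup of $\rho(G)=S$, so it equals $S$. It follows that $P_G/P'$ is a quotient of $P_G\cap\ker\rho$, which is solvable. Being also perfect, $P_G/P'$ is trivial.
\end{proof}

\section{Projective models of homotopy types}\label{sec:main}

Write $T_r=(\CC^\times)^r$, so that $BT_r=(\CP)^r$, and let $\mu_e\subset\CC^\times$ be the group of $e$-th roots of unity. The $e$-th power map of $T_r$ is a central extension, classified by a map
\[c_e\colon BT_r\longrightarrow K(\mu_e^r,2).\]
For a suitable identification $\mu_e\cong\ZZ/e$, this is reduction modulo $e$. A space is \emph{$\pi$-finite} if it is connected, its homotopy groups are finite, and only finitely many of them are non-trivial.

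\subsection{Homological models}

\begin{lemma}\label{lem:profinite}
Any fibration over $BT_r$ with $\pi$-finite fiber is pulled back along $c_e$, for some $e\geq2$.
\end{lemma}

\begin{proof}
By obstruction theory, the classifying space of the monoid of self-equivalences of a $\pi$-finite space is $\pi$-finite. The classifying map of our fibration lifts to its universal cover. So it is enough to show that, for $Z$ simply-connected and $\pi$-finite, the map
\[\colim_e\Map(K((\ZZ/e)^r,2),Z)\longrightarrow\Map(K(\ZZ^r,2),Z)\]
is a weak equivalence, where the integers $e$ are ordered by divisibility. Filtered colimits preserve fiber sequences, so induction on the Postnikov tower of $Z$ reduces this to the isomorphism
\[\colim_eH^*(K((\ZZ/e)^r,2);\FF_p)\cong H^*(K(\ZZ^r,2);\FF_p)\]
for each prime $p$. This is classical \cite[\S6]{AM}: the analogue for $K(-,1)$ is a direct computation, and the bar spectral sequence carries it to $K(-,2)$.
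\end{proof}

\begin{proposition}\label{prop:homological}
Let $K\to BT_r$ be a map with $\pi$-finite homotopy fiber, and let $N\geq 1$ be such that $\pi_iK=0$ for $i>N+1$. There are an integer $e\geq2$ and a finite group $\widetilde\Delta$ with a central subgroup $\mu_e^r$, such that the toral group
\[H=(\widetilde\Delta\times T_r)/\{(z,z^{-1})\;;\;z\in\mu_e^r\}\]
admits an $N$-acyclic map $BH\to K$. The composite $BH\to BT_r$ is induced by $(\delta,t)\mapsto t^e$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:profinite} we can write $K=K_e\times_{K(\mu_e^r,2)}BT_r$, where $K_e$ is $\pi$-finite and has no homotopy above degree $N+1$. Apply Theorem \ref{thm:resolution} to $L=K_e$, with $S$ the alternating group of degree five and $\gamma$ constant. We get a finite group $\Delta$ and an $N$-acyclic map $B\Delta\to K_e$. Its pullback
\[B\Delta\times_{K(\mu_e^r,2)}BT_r\longrightarrow K\]
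is $N$-acyclic as well. Let $\alpha\in H^2(\Delta;\mu_e^r)$ be the class of $B\Delta\to K(\mu_e^r,2)$, and let $\widetilde\Delta$ be the central extension of $\Delta$ with class $-\alpha$. The homomorphism $H\to\Delta\times T_r$ sending $(\delta,t)$ to $(\bar\delta,t^e)$ is a central extension by $\mu_e^r$, with class $c_e-\alpha$. So $BH$ is the homotopy fiber of $c_e-\alpha$, which is the above fiber product.
\end{proof}

\subsection{The realization theorem}

\begin{theorem}\label{thm:main}
Let $K$ be a connected space and $r\geq2$. Assume that there is a map $K\to BT_r$ which is surjective on $\pi_2$ and whose homotopy fiber has finite homotopy groups. Then, for every $n\geq2$, there are a smooth complex projective variety $X$ of dimension $n$ and an $n$-connected map $X\to K$.
\end{theorem}

\begin{proof}
Put $N=2n$ and $\pi=\pi_1K$. A variety of dimension $n$ is a complex of dimension $2n$, so any map from it to $t_{\leq 2n}K$ lifts to $K$. We may therefore replace $K$ by $t_{\leq2n}K$. Let $BH\to K$ be the $N$-acyclic map of Proposition \ref{prop:homological}.

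We first complete $H$ to a gluing datum. Let $u(\delta,t)=t_r^e$. Its kernel is
\[H_1=(\widetilde\Delta\times T_{r-1})/\mu_e^{r-1},\qquad\text{with}\qquad C=\pi_0H_1=\widetilde\Delta/\mu_e^{r-1}.\]
Let $K_1$ be the homotopy fiber of the last coordinate $K\to B\CC^\times$. This coordinate is surjective on $\pi_2$, so $\pi_1K_1=\pi$. The map $BH_1\to K_1$ is a pullback of $BH\to K$, so it is $N$-acyclic. Hence $C\to\pi$ is onto, and its kernel $P$ is perfect. The element $g$ of Section \ref{sec:amalgams} has order $e\geq2$ in $C$. It belongs to $P$, because it lies in the identity component of $H$.

Let $G\supset C$ be given by Theorem \ref{thm:embedding}. Then
\begin{equation}\label{eq:relative}
H_i(BG,BC;M)=0\quad\text{for }i\leq N
\end{equation}
and all $\pi$-modules $M$. As $N\geq3$, the restriction $H^2(G;\mu_e^{r-1})\to H^2(C;\mu_e^{r-1})$ is onto. So the central extension $\widetilde\Delta$ of $C$ is the restriction of a central extension $\widetilde G$ of $G$ by $\mu_e^{r-1}$. The group
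\[\Gamma=(\widetilde G\times T_{r-1})/\mu_e^{r-1}\]
is toral, contains $H_1$ with finite index, and has $\pi_0\Gamma=G$. Thus $(H,u,\Gamma)$ is a gluing datum. Let $\Pi$ be its amalgam.

Next we compare $\Pi$ with $K$. By \eqref{eq:pi1} and Theorem \ref{thm:embedding}(2) we have $\pi_1\Pi=\pi$, and the maps $BH\to\Pi$ and $BH\to K$ induce the same surjection on fundamental groups. The pair $(B\Gamma,BH_1)$ fibers over $(BG,BC)$ with fiber $BT_{r-1}$, and the monodromy is trivial on homology. By excision, the relative Serre spectral sequence and \eqref{eq:relative},
\[H_i(\Pi,BH;\ZZ[\pi])\cong H_i(B\Gamma,BH_1;\ZZ[\pi])=0\quad\text{for }i\leq N.\]
So $BH\to\Pi$ is $(N-1)$-acyclic, by Lemma \ref{lem:acyclic}(2). Let $BH^+$ be the plus construction with respect to the kernel of $\pi_0H\to\pi$. Lemma \ref{lem:acyclic}(3) gives two $N$-connected maps
\[\Pi\longleftarrow BH^+\longrightarrow K.\]

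By Theorem \ref{thm:amalgam}, there are a smooth projective $n$-fold $X$ and an $n$-connected map $X\to\Pi$. Since $X$ has real dimension $N$, this map lifts to $BH^+$. The lift is $n$-connected because $N>n$, and so is its composite with $BH^+\to K$.
\end{proof}

\begin{remark}
The groups, representations and linear sections used in the proof can all be chosen over $\overline\QQ$. So $X$ may be taken to be defined over a number field.
\end{remark}

\subsection{Homotopy groups}

\begin{corollary}\label{cor:product}
If $K$ is a connected space with finite homotopy groups, then $K\times\CP\times\CP$ is projectively approximable. In particular, let $n\geq 3$, let $\pi$ be a finite group and let $A_2,\dots,A_{n-1}$ be finite $\pi$-modules. There is a smooth projective $n$-fold $X$ with
\[\pi_1X=\pi,\qquad\pi_2X=A_2\oplus\ZZ^2,\qquad\pi_iX=A_i\quad\text{for }3\leq i<n.\]
\end{corollary}

\begin{proof}
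Apply Theorem \ref{thm:main} to the projection onto $\CP\times\CP$. For the second claim, take for $K$ any Postnikov system with the given homotopy groups.
\end{proof}

\begin{corollary}\label{cor:simply}
A simply-connected space $K$ of finite type which is rationally equivalent to $(\CP)^r$, with $r\geq2$, is projectively approximable.
\end{corollary}

\begin{proof}
The group $\pi_2K$ is finitely generated of rank $r$, and the higher homotopy groups are finite. Apply Theorem \ref{thm:main} to the map from $K$ to $K(\pi_2K/\mathrm{torsion},2)$.
\end{proof}

\begin{example}
Corollary \ref{cor:product} applies to the spaces $K(\ZZ/\ell,j)$, to all simply-connected Moore spaces of finite groups, and to the base point component of $\Omega^\infty S^\infty$. The last case gives projective varieties whose homotopy groups in degrees $3\leq i<n$ are the stable homotopy groups of spheres. Corollary \ref{cor:simply} applies to $\Omega S^3\times\CP$. It gives simply-connected projective varieties whose integral cohomology in degrees less than $n$ is the tensor product of a divided power algebra and a polynomial algebra, each on one class of degree two.
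\end{example}

\subsection{Configuration spaces}
Let $X$ be a smooth projective variety of dimension $n$, and let $\Conf_k(X)\subset X^k$ be the space of $k$ distinct ordered points. Over $\QQ$, it is modeled by the dg-algebra of Kriz \cite{Kr} and Totaro \cite{To1}. This algebra is generated over $H^*(X^k)$ by classes of degree $2n-1$, whose differentials are the classes of the diagonals, and it can be written down over any field. Cirici and Horel \cite{CH2} show that its $\ell$-adic version is a tame model under their hypothesis on Frobenius. No lower bound on $\ell$ in terms of the dimension can take the place of that hypothesis.

\begin{corollary}\label{cor:conf}
For every prime $\ell$ there is a simply-connected smooth projective sixfold $X$ with the following properties. In degrees $\leq5$, the ring $H^*(X;\QQ)$ is a polynomial algebra on two divisor classes. For every $k\geq1$, there is a triple Massey product in $H^5(\Conf_k(X);\FF_\ell)$ which does not contain zero, and $C^*(\Conf_k(X);\FF_\ell)$ is not quasi-isomorphic to the Kriz--Totaro algebra over $\FF_\ell$.
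\end{corollary}

\begin{proof}
Let $x,y,z$ be the fundamental classes of $K(\ZZ/\ell,2)^3$, and let $K$ be the homotopy fiber of the map $(xy,yz)$ to $K(\ZZ/\ell,4)^2$. Corollary \ref{cor:product} gives a sixfold $X$ with a $6$-connected map to $K\times\CP\times\CP$. This determines $H^*(X;\QQ)$ in degrees $\leq 5$. Since $b_2=2$, we have $h^{2,0}=0$, so $H^2(X;\QQ)$ is spanned by divisors.

Let $Z$ be obtained from $S^2\vee S^2\vee S^2$ by attaching a $5$-cell along the triple Whitehead product $[\iota_1,[\iota_2,\iota_3]]$. The Massey product of the three classes of degree two generates $H^5(Z;\FF_\ell)$, with no indeterminacy \cite{UM}. Since $H^4(Z;\FF_\ell)=0$, these classes are the pullbacks of $x,y,z$ along a map $Z\to K$. As $Z$ has dimension five, this map lifts to $X$. It lifts further along the first projection $\Conf_k(X)\to X$, because $\Conf_k(X)\to X^k$ is $11$-connected. By naturality, the product $\langle x,y,z\rangle$ in the cohomology of $\Conf_k(X)$ does not contain zero.

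On the other hand, in degrees $\leq10$ the Kriz--Totaro algebra is $H^*(X^k;\FF_\ell)$ with zero differential. So in this algebra every defined triple product of classes of degree two contains zero.
\end{proof}

\begin{thebibliography}{DGMS}

\bibitem[AH]{AH} M.~F. Atiyah and F.~Hirzebruch, \emph{Analytic cycles on complex manifolds}, Topology \textbf{1} (1962), 25--45.

\bibitem[AM]{AM} M.~Artin and B.~Mazur, \emph{Etale homotopy}, Lecture Notes in Math. 100, Springer, 1969.

\bibitem[BDH]{BDH} G.~Baumslag, E.~Dyer and A.~Heller, \emph{The topology of discrete groups}, J. Pure Appl. Algebra \textbf{16} (1980), 1--47.

\bibitem[BK]{BK} A.~K. Bousfield and D.~M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem[CH1]{CH1} J.~Cirici and G.~Horel, \emph{\'Etale cohomology, purity and formality with torsion coefficients}, J. Topol. \textbf{15} (2022); corrected version, arXiv:1806.03006.

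\bibitem[CH2]{CH2} J.~Cirici and G.~Horel, \emph{On the $\ell$-adic homotopy type of configuration spaces}, arXiv:2606.31949.

\bibitem[DGMS]{DGMS} P.~Deligne, P.~Griffiths, J.~Morgan and D.~Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. \textbf{29} (1975), 245--274.

\bibitem[Dr]{Dr} E.~Dror, \emph{Acyclic spaces}, Topology \textbf{11} (1972), 339--348.

\bibitem[Ek1]{Ek1} T.~Ekedahl, \emph{Two examples of smooth projective varieties with nonzero Massey products}, in: Algebra, algebraic topology and their interactions, Lecture Notes in Math. 1183, Springer, 1986, 128--132.

\bibitem[Ek2]{Ek2} T.~Ekedahl, \emph{Approximating classifying spaces by smooth projective varieties}, arXiv:0905.1538.

\bibitem[EM]{EM} S.~Eilenberg and S.~Mac Lane, \emph{On the groups $H(\Pi,n)$, II}, Ann. of Math. \textbf{60} (1954), 49--139.

\bibitem[GM]{GM} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

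\bibitem[HH]{HH} J.-C. Hausmann and D.~Husemoller, \emph{Acyclic maps}, Enseign. Math. \textbf{25} (1979), 53--75.

\bibitem[HW]{HW} R.~Hu and G.~Wang, \emph{$\QQ_p$-homotopy types and applications to topology and algebraic geometry}, arXiv:2608.25389.

\bibitem[Kr]{Kr} I.~Kriz, \emph{On the rational homotopy type of configuration spaces}, Ann. of Math. \textbf{139} (1994), 227--237.

\bibitem[KT]{KT} D.~M. Kan and W.~P. Thurston, \emph{Every connected space has the homology of a $K(\pi,1)$}, Topology \textbf{15} (1976), 253--258.

\bibitem[NS]{NS} Yu.~P. Nesterenko and A.~A. Suslin, \emph{Homology of the general linear group over a local ring, and Milnor's $K$-theory}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{53} (1989), 121--146.

\bibitem[Qu]{Qu} D.~Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. \textbf{96} (1972), 552--586.

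\bibitem[Se]{Se} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico, 1958, 24--53.

\bibitem[To1]{To1} B.~Totaro, \emph{Configuration spaces of algebraic varieties}, Topology \textbf{35} (1996), 1057--1067.

\bibitem[To2]{To2} B.~Totaro, \emph{The Chow ring of a classifying space}, in: Algebraic $K$-theory, Proc. Sympos. Pure Math. 67, Amer. Math. Soc., 1999, 249--281.

\bibitem[UM]{UM} H.~Uehara and W.~S. Massey, \emph{The Jacobi identity for Whitehead products}, in: Algebraic geometry and topology, Princeton Univ. Press, 1957, 361--377.

\end{thebibliography}

\end{document}
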